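\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bq}{\mathbb Q}
\newcommand{\sN}{\mathsf N}
\newcommand{\sU}{\mathsf U}
\newcommand{\sP}{\mathsf P}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}

\title[Second moment of degree three $L$-functions]{A uniform bound for the second moment of degree three $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

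\begin{document}

\begin{abstract}
Let $F$ be a Hecke cusp form for $\SL(3,\bz)$ with spectral parameter $\mu_F$. For $\|\mu_F\|\le T^{1/2}$ we prove
$$\int_T^{2T}|L(F,1/2+it)|^2dt\ll_\varepsilon T^{1+\varepsilon}\big(T^{1/4}+\|\mu_F\|\big),$$
with a constant independent of $F$. This saves a power of $T$ over the trivial bound whenever $\|\mu_F\|\le T^{1/2-\eta}$, $\eta>0$. We also prove the conjectured bound $T^{1+\varepsilon}$ on average over the Hecke--Maa\ss\ forms with $\|\mu_F\|\le R$, for $T^{1/4}\le R\le T^{1/2}$. As applications we obtain a hybrid subconvexity bound and an error term in the Rankin--Selberg problem which is uniform in the form.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a Hecke cusp form for $\SL(3,\bz)$, not necessarily spherical, with Hecke eigenvalues $\lambda(m_1,m_2)$. Write $\lambda(m)=\lambda(1,m)$ and $L(F,s)=\sum\lambda(m)m^{-s}$. Let $\mu_F=(\mu_1,\mu_2,\mu_3)$ be the infinitesimal character of $F$ (for a Maa\ss\ form, its Langlands parameters), and put $\|\mu_F\|=\max|\mu_j|$. We study
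$$M_F(T)=\int_T^{2T}|L(F,1/2+it)|^2dt .$$
The Lindel\"of hypothesis predicts $M_F(T)\ll T^{1+\varepsilon}$, and the mean value theorem for Dirichlet polynomials gives $T^{3/2+\varepsilon}$. Both statements are uniform for $\|\mu_F\|\le T$. For a \emph{fixed} form, Pal \cite{Pa} was the first to lower the exponent $3/2$, obtaining $3/2-3/32$, and Dasgupta, Leung and Young \cite{DLY} reached $4/3$. Our main result lowers the exponent further and allows the form to vary with $T$.

\begin{thm}\label{main}
Let $T\ge2$ and let $F$ be a Hecke cusp form for $\SL(3,\bz)$ with $\|\mu_F\|\le T^{1/2}$. Then
\begin{equation}\label{maineq}
M_F(T)\ll_\varepsilon T^{1+\varepsilon}\big(T^{1/4}+\|\mu_F\|\big).
\end{equation}
The implied constant depends only on $\varepsilon$.
\end{thm}

Thus $M_F(T)\ll T^{5/4+\varepsilon}$ holds simultaneously for all forms with $\|\mu_F\|\le T^{1/4}$, and a power saving persists up to $\|\mu_F\|=T^{1/2-\eta}$. This range is the natural one for an argument which embeds $F$ in a spectral family. A unit ball around a generic parameter of size $T^{1/2}$ already has Plancherel measure $T^{3/2}$.

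We do not reach the conjectured exponent $1$ for an individual form. We do obtain it for almost all forms, when $T$ is as large as the fourth power of the spectral parameter.

\begin{thm}\label{avg}
Let $T\ge 2$ and $T^{1/4}\le R\le T^{1/2}$. Summing over normalized Hecke--Maa\ss\ cusp forms, we have
$$\sum_{\|\mu_F\|\le R}M_F(T)\ll_\varepsilon R^5T^{1+\varepsilon}.$$
\end{thm}

The sum has $\asymp R^5$ terms for large $R$, by Weyl's law \cite{Mi}. For forms in generic position, the spectral large sieve of Blomer and Buttcane \cite{BB}, applied to each $t$, gives such a bound for $R\ge T^{1/2}$.

The Eisenstein analogue of $M_F(T)$ is the sixth moment of the zeta function. There the exponent $5/4$ follows from Heath-Brown's twelfth moment \cite{Hb}, and de Faveri and Pandey \cite{dFP} recently lowered it to $5/4-1/60$. Both arguments use that the $L$-function factors. For a fixed cusp form, Aggarwal, Leung and Munshi \cite{ALM} proved the bound $T^{5/4+\varepsilon}$ for the integral over $[T,T+T^{2/3}]$.

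The papers \cite{ALM,Pa,DLY} use the delta method, Voronoi summation and duality. We keep the duality step, and replace the rest by pairing a vector in the representation of $F$ with a Poincar\'e series. Several ingredients come from earlier work. Bounding a period by choosing a vector with extra invariance goes back to Bernstein and Reznikov \cite{BR} and Venkatesh \cite{Ve}. Our vector is of the microlocal kind developed in \cite{NV,JN,Ne}, and we control it through Kostant's reduction of central elements \cite{Ko}. The treatment of the Kloosterman sums is a variant of the decompositions in \cite{BB,KN}, combined with the diagonalization by Dirichlet characters used in \cite{DLY}.

\subsection{Applications}

\subsubsection{Hybrid subconvexity}
The convexity bound is $L(F,1/2+it)\ll|t|^{3/4+\varepsilon}$ for $\|\mu_F\|\le |t|$.

\begin{cor}\label{cor1}
If $|t|\ge2$ and $\|\mu_F\|\le|t|^{1/2}$, then
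$$L(F,1/2+it)\ll_\varepsilon |t|^{5/8+\varepsilon}+|t|^{1/2+\varepsilon}\|\mu_F\|^{1/2}.$$
\end{cor}

For fixed $F$ this is the exponent of \cite{ALM}, so the content of the corollary is its uniformity. Nelson \cite{Ne} has a uniform subconvexity bound in a wider range, with a much smaller saving.

\subsubsection{The Rankin--Selberg problem}
Let $\varphi$ be a Hecke cusp form for $\SL(2,\bz)$. Let $t_\varphi$ be its weight if it is holomorphic and its spectral parameter otherwise, and put $c_\varphi=L(\mathrm{Sym}^2\varphi,1)/\zeta(2)$. For fixed $\varphi$, the classical exponent $3/5$ in the error term for $\sum_{n\le X}\lambda_\varphi(n)^2$ was first improved by Huang \cite{Hu}, and later lowered in \cite{Pa} and to $4/7$ in \cite{DLY}.

\begin{cor}\label{cor2}
Uniformly in $\varphi$ and $X\ge2$,
$$\sum_{n\le X}\lambda_\varphi(n)^2=c_\varphi X+O_\varepsilon\Big((Xt_\varphi)^\varepsilon\big(X^{5/9}+(Xt_\varphi)^{1/2}\big)\Big).$$
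\end{cor}

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$ and $\iota=2\pi i$. We fix a small $\delta>0$ and assume that $T$ is large in terms of $\delta$. The notation $X\lle X'$ means $X\ll_\delta T^{K\delta}X'$ for an absolute constant $K$. A quantity is \emph{negligible} if it is $O_{\delta,k}(T^{-k})$ for every $k$. No implied constant depends on $F$. We write $x\sim X$ for $X\le x<2X$.

\section{Sketch of the proof}

Take $F$ fixed and $N=T^{3/2}$. By duality we must bound $\sum_{m\sim N}b_m\lambda(m)$, where $b_m$ is a superposition of the functions $m^{-it}$ with $t\sim T$. This sum is the inner product of a vector $\phi$ in the representation of $F$ with a Poincar\'e series. In Section \ref{Svec} we choose $\phi$, depending on a parameter $\kappa$, so that the Poincar\'e series may be thickened by the lower unipotent matrices with entries
$$\nu_{21},\ \nu_{32}\ll\kappa^{-2},\qquad \nu_{21}-\nu_{32}\ll\kappa^{-3},\qquad \nu_{31}\ll\kappa^{-3}.$$
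After Cauchy's inequality, the diagonal contributes $\kappa^5$ to $M_F(T)$.

In Section \ref{Spoin} we translate by a Weyl element. Because $b_m$ oscillates, the off-diagonal then involves only moduli $c_1,c_2\ll T/\kappa^3$. Each term is attached to a rational point of the plane with denominators dividing $c_1$ and $c_2$. The shape of the thickening forces the points which interact with a given one to lie near a short line segment. Counting them gives $T^2/\kappa^3$, and $\kappa=T^{1/4}$ balances the two contributions.

The count fails near rational points of small height, which carry too many terms. Weil's bound (Section \ref{Skl}) and an integration by parts (Section \ref{Snorm}) reduce the excess to a weight $\fm$. In Section \ref{Sexc} we show that wherever $\fm\ge M$, the corresponding lattice has a vector in a convex body of volume $1/M$. By Rankin--Selberg theory such lattices carry only a proportion $1/M$ of the mass of $\phi$, and this compensates for the weight.

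For large $\mu_F$ we take $\kappa=\|\mu_F\|$, twist the vector by one coordinate of $\mu_F$, and change the shape of the thickening. The diagonal then contributes $T\kappa$.

\section{Proof of the corollaries}

\subsection{Proof of Corollary \ref{cor1}}
Replacing $F$ by its dual, we may assume $t=T>0$. The claim follows from \eqref{afe} and from Proposition \ref{bil} with $\beta$ a point mass. \qed

\subsection{Proof of Corollary \ref{cor2}}
We have $\sum\lambda_\varphi(n)^2n^{-s}=\zeta(s)L(F,s)/\zeta(2s)$, where $F=\mathrm{Sym}^2\varphi$ is a cusp form \cite{GJ} with $\|\mu_F\|\ll t_\varphi$. Up to height $T$ the conductor of $L(F,s)$ is $O(T(T+t_\varphi)^2)$. Using the approximate functional equation and the mean value theorem at heights $O(t_\varphi^2)$, and Theorem \ref{main} above them, we get for all $T\ge1$
$$\int_{-T}^T|L(F,1/2+it)|^2dt\ll(Tt_\varphi)^\varepsilon\, T\,(T^{1/4}+t_\varphi).$$
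Bound the indicator function of $[0,1]$ above and below by smooth functions which agree with it outside $[1-1/T_0,1+1/T_0]$. Their Mellin transforms are $O(|s|^{-1}(1+|s|/T_0)^{-10})$. Shift the contour to $\Re s=1/2$ and apply Cauchy's inequality with the second moment of $\zeta$. The error is
$$\ll(Xt_\varphi)^\varepsilon\big(X/T_0+X^{1/2}(T_0^{1/8}+t_\varphi^{1/2})\big),$$
and we take $T_0=X^{4/9}$. \qed

\section{Preliminaries}

\subsection{Coordinates}
Let $G=\mathrm{PGL}(3,\br)$, identified with $\SL(3,\br)$, and let $\Gamma=\SL(3,\bz)$. We embed $\GL(2)$ in the upper left corner, and put
$$n(x,y,z)=\begin{pmatrix}1&x&z\\&1&y\\&&1\end{pmatrix},\quad a=a(a_1,a_2)=\begin{pmatrix}a_1\\&a_2\\&&1\end{pmatrix},\quad\bar n(\nu)=\begin{pmatrix}1\\\nu_1&1\\\nu_3&\nu_2&1\end{pmatrix}.$$
Set $\theta=\theta(a)=a_1/a_2^2$. Let $\sN=\{n(x,y,z)\}$ and $\sU=\{n(0,y,z)\}$, and let $\sP=\sU\cdot\GL(2)$. For $g=n(x,y,z)a\bar n(\nu)$ the Haar measure is $dg=a_1^{-2}\,dx\,dy\,dz\,d^\times a\,d\nu$.

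\subsection{Whittaker functions}
Let $\pi\subset L^2(\Gamma\backslash G)$ be the irreducible representation generated by $F$. A smooth vector $\phi\in\pi$ has a Whittaker function $W=W_\phi$ such that, for $m_1,m_2\ge1$,
\begin{equation}\label{four}
\int_{\sN(\bz)\backslash\sN}\phi(n(x,y,z)g)e(-m_2x-m_1y)\,dn=\frac{\lambda(m_1,m_2)}{m_1m_2}W(a(m_1m_2,m_1)g).
\end{equation}
Put $\|W\|^2=\int|W(a\bar n(\nu,0,0))|^2|a_2/a_1|\,d^\times a\,d\nu$, with $a\in(\br^\times)^2$ and $\nu\in\br$. By Rankin--Selberg theory \cite[\S4]{JS},
\begin{equation}\label{norm}
\|\phi\|^2=c_0\operatorname{Res}_{s=1}L(F\times\tilde F,s)\,\|W_\phi\|^2
\end{equation}
with an absolute constant $c_0$. In particular $\|W\|$ is $G$-invariant. Every smooth function on $\GL(2,\br)$ which transforms on the left by $e(x)$ under $n(x,0,0)$, and has compact support modulo these matrices, is the restriction of some $W_\phi$ \cite[Proposition 5]{Ja}. We also use
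\begin{equation}\label{rs}
\operatorname{Res}_{s=1}L(F\times\tilde F,s)\ll(1+\|\mu_F\|)^\varepsilon,\qquad\sum_{m_1^2m_2\le X}|\lambda(m_1,m_2)|^2\ll(1+\|\mu_F\|)^\varepsilon X.
\end{equation}
These follow from \cite[Theorem 2]{Li}. That theorem gives the second bound with an extra factor $X^\varepsilon$, which a contour shift removes once $X$ exceeds a large power of $1+\|\mu_F\|$.

Since $\pi$ is generic and unitary, $\mu_F$ has the form $(it+\sigma,it-\sigma,-2it)$ with $t$ real, up to order. So some $\mu_j$ is purely imaginary.

\subsection{Lattices with a short vector}

\begin{lemma}\label{mass}
Let $\mathcal B\subset\br^3$ be a symmetric convex body. Let $\mathcal X$ be the set of $g\in\Gamma\backslash\SL(3,\br)$ for which $\bz^3g$ or $g^{-1}\bz^3$ has a nonzero vector in $\mathcal B$. Then every smooth $\phi\in\pi$ satisfies
$$\int_{\mathcal X}|\phi|^2\ll(1+\|\mu_F\|)^\varepsilon\vol(\mathcal B)\|W_\phi\|^2.$$
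\end{lemma}

\begin{proof}
Passing to $\phi({}^tg^{-1})$ and using \eqref{norm}, it suffices to treat $\bz^3g$. Let $|\cdot|_{\mathcal B}$ be the norm with unit ball $\mathcal B$, and $e_3=(0,0,1)$. Majorize the indicator function by the number of primitive vectors in $\mathcal B$. The Rankin--Selberg unfolding and \eqref{four} bound the integral by a constant times
$$\int_{\sN\backslash G}|W(g)|^2\sum_{m_1^2m_2\le|e_3g|_{\mathcal B}^{-3}}|\lambda(m_1,m_2)|^2dg\ll(1+\|\mu_F\|)^\varepsilon\int_{\sN\backslash G}\frac{|W(g)|^2}{|e_3g|_{\mathcal B}^{3}}dg.$$
By the Iwasawa decomposition, the last integral is a constant multiple of
$$\int_{\mathrm{SO}(3)}\|\pi(k)W\|^2|e_3k|_{\mathcal B}^{-3}dk\asymp\|W\|^2\vol(\mathcal B).\qedhere$$
\end{proof}

\subsection{Approximate functional equation}
Let $\|\mu_F\|\le T^{1/2}$ and $T\le t\le2T$. By \cite[Theorem 5.3]{IK}, Stirling's formula and a dyadic partition,
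\begin{equation}\label{afe}
L(F,\tfrac12+it)\lle1+\sum_N\int_{-\log T}^{\log T}|S_N(t+v)|\,dv,\qquad S_N(t)=\sum_m\frac{\lambda(m)}{m^{1/2+it}}V\Big(\frac mN\Big).
\end{equation}
Here $N\le T^{3/2+\delta/2}$ runs over powers of two, and $V\in C_c^\infty([1/2,2])$ depends only on $\delta$.

\section{Choice of the vector}\label{Svec}

We fix $\kappa$ and $Y$, and define $A,Z,B$, so that
\begin{equation}\label{par}
T^\delta\le Y\le\kappa\le T^{1/2},\qquad A=\kappa Y\ge T^{1/2+\delta},\qquad Z=AY,\qquad B=A\kappa.
\end{equation}
Thus $A\le Z\le B\le A^2$. We also fix $\tau\in\br$ and assume
\begin{equation}\label{fam}
\|\mu_F\|\le\kappa,\qquad|\tau|\le\kappa,\qquad\prod_j|\mu_j-i\tau|\le B.
\end{equation}

\subsection{Derivatives}
Let $E_{ij}$ be the matrix units. We give sizes to a basis of $\mathfrak{sl}_3$ as follows:
$$\begin{array}{c|c|c}
e_+=E_{12}+E_{23}&h=E_{11}-E_{33}&e_-=E_{21}+E_{32}\\\hline 1&\kappa/Y&\kappa^2
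\end{array}$$
$$\begin{array}{c|c|c|c|c}
X_2=E_{13}&X_1=E_{12}-E_{23}&X_0=E_{11}-2E_{22}+E_{33}&X_{-1}=E_{21}-E_{32}&X_{-2}=E_{31}\\\hline
1/Z&1/Y&\kappa&B&B
\end{array}$$
Let $|\cdot|$ be the $\ell^1$-norm with these weights. Up to constants, the nonzero brackets with $e_-$, $X_{-1}$, $X_{-2}$ are
\begin{align*}
\ad e_-&:\ e_+\mapsto h\mapsto e_-,\quad X_j\mapsto X_{j-1}\ (j>-2),\\
\ad X_{-1}&:\ X_2\mapsto e_+\mapsto X_0\mapsto e_-\mapsto X_{-2},\quad X_1\mapsto h\mapsto X_{-1},\\
\ad X_{-2}&:\ X_2\mapsto h\mapsto X_{-2},\quad X_1\mapsto e_-,\quad e_+\mapsto X_{-1}.
\end{align*}
Comparing sizes, we find the operator norms
\begin{equation}\label{adb}
|\ad e_-|\ll A,\qquad|\ad X_{-1}|\ll Z,\qquad|\ad X_{-2}|\ll B.
\end{equation}

Call a Whittaker function $W$ \emph{standard} if, on $\GL(2,\br)$,
$$W(a\bar n(\nu,0,0))=\theta^{i\tau}\,w(a_2,Y\log\theta,Z\nu)$$
for $\theta>0$, and $W$ vanishes for $\theta<0$. Here $w$ is supported in $[0.9,1.1]\times[-1,1]^2$ and each of its derivatives is $O(1)$.

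\begin{lemma}\label{std}
If $W$ is standard and $0\ne\Xi\in\mathfrak{sl}_3$, then $|\Xi|^{-1}\pi(\Xi)W$ is standard.
\end{lemma}

\begin{proof}
Define left derivatives by
$$W[\Xi_1\cdots\Xi_k](g)=\partial_{t_1}\cdots\partial_{t_k}W(e^{t_1\Xi_1}\cdots e^{t_k\Xi_k}g)\big|_{t=0},$$
so that $\pi(\Xi)W(g)=W[\Ad(g)\Xi](g)$. Put $\partial_j=a_j\partial/\partial a_j$. At $g=a\bar n(\nu,0,0)$ this gives
\begin{equation}\label{act}
\begin{gathered}
\pi(E_{23})=\iota a_2,\quad\pi(E_{13})=\iota a_2\nu,\quad\pi(E_{12})=\iota a_2\theta-\nu(\partial_1-\partial_2)-\nu^2\partial_\nu,\\
\pi(E_{21})=\partial_\nu,\quad\pi(E_{11})=\partial_1+\nu\partial_\nu,\quad\pi(E_{22})=\partial_2-\nu\partial_\nu,\quad \pi(E_{33})=-\partial_1-\partial_2,\\
\pi(E_{31})W=a_1^{-1}W[E_{31}],\quad\pi(e_-)W=a_2^{-1}W[e_-]+(1-\theta)\partial_\nu W-\nu a_1^{-1}W[E_{31}].
\end{gathered}
\end{equation}
Since $(2\partial_1+\partial_2)\theta=0$, the claim follows for $e_+,h,X_2,X_1,X_0$. For the other three basis vectors it suffices to show that $\kappa^{-2}W[e_-]$ and $B^{-1}W[E_{31}]$ have the standard shape on $\GL(2)$.

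In $W[\,\cdot\,]$, a central element acts by its scalar, and a leftmost factor $E_{12},E_{23},E_{13}$ may be replaced by $\iota,\iota,0$ respectively. The Casimir element $\sum E_{ij}E_{ji}$ has scalar $O(\kappa^2)$, and it reduces to $2\iota e_-$ plus a quadratic polynomial in the $E_{jj}$. This settles $W[e_-]$.

Next take the symmetrization of $\det(E_{ij}-i\tau\delta_{ij})$. It is central, with scalar $\prod(\mu_j-i\tau)+O(\kappa^2)\ll B$. (This fixes our sign convention for $\mu_F$.) Give $E_{ij}$ degree $1+i-j$ and $\tau$ degree $1$. The determinant has degree $3$, and each commutator lowers the degree by one. With $d_j=E_{jj}-i\tau$, our element therefore reduces to
$$\iota^2E_{31}+d_1d_2d_3-\iota e_-d_1+\iota E_{21}h,$$
plus a bounded combination of $E_{21}$, $e_-$ and monomials of degree at most two in $\tau$ and the $E_{jj}$. On functions of the standard shape, the left derivatives $d_1$ and $d_3$ cost $Y$, while $d_2$ costs $\kappa$, $h$ costs $1$ and $E_{21}$ costs $Z$. So every term other than $\iota^2E_{31}$ costs $O(\kappa^2Y)=O(B)$.
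\end{proof}

From now on $W=W_\phi$ is the standard function attached to one fixed $w\ne0$. Thus $\|W\|^2\asymp(YZ)^{-1}$.

\subsection{Thickening}
A \emph{seed} is a smooth function $f$ on $G$ with $f(n(x,y,z)g)=e(x+y)f(g)$ and the following two properties. It is supported on the elements $na\bar n(\nu)$, $a_1,a_2>0$, for which the five coordinates
\begin{equation}\label{coord}
\log a_2,\qquad Y\log\theta,\qquad Z(\nu_1-\nu_2),\qquad A\nu_2,\qquad B\nu_3
\end{equation}
are $O(1)$. Its derivatives of order $k$ in these coordinates are $O_k(T^2(\kappa/Y)^k)$. Inner products and norms involving $f$ are taken over $\sN\backslash G$.

\begin{lemma}\label{seed}
There is a seed $f$ with
$$|\langle W,f\rangle|\gg\frac{\|W\|^2}{AB},\qquad\|f\|^2\ll\frac{\|W\|^2}{AB}.$$
If $Y=\kappa$ and $\tau=0$, we may take $f$ bounded and independent of $F$.
\end{lemma}

\begin{proof}
Write $\bar n(\nu)=\bar n(\nu_1-\nu_2,0,0)\,k$, where
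$$k=\bar n(\nu_2,\nu_2,\nu_3)=\exp\big(\nu_2e_-+(\nu_3-\nu_2^2/2)X_{-2}\big).$$
Suppose $|A\nu_2|,|B\nu_3|\le\epsilon$ for a small constant $\epsilon$, and put $W'=\pi(k)W$. By \eqref{adb} we have $|\Ad(k^{-1})-1|\ll\epsilon$. So Lemma \ref{std} gives
\begin{equation}\label{sob}
\|\pi(\Xi_1\cdots\Xi_r)W'\|\ll_r|\Xi_1|\cdots|\Xi_r|\,\|W\|,
\end{equation}
and also
$$\|(\pi(E_{23})-\iota)W'\|\le\|(\pi(E_{23})-\iota)W\|+O(\epsilon)\|W\|.$$
Hence $\|(a_2-1)W'\|\le\|W\|/8$. By \eqref{act}, the elements
$$E_{13}\qquad\text{and}\qquad E_{23}^2X_1+E_{23}E_{13}(E_{11}-E_{22})-E_{13}^2E_{21}$$
act on $\GL(2)$ as multiplication by $\iota a_2\nu$ and by $(\iota a_2)^3(\theta-1)$. Therefore \eqref{sob} gives
$$\|a_2\nu W'\|\ll Z^{-1}\|W\|,\qquad\|a_2^3(\theta-1)W'\|\ll\Big(\frac1Y+\frac\kappa Z+\frac B{Z^2}\Big)\|W\|\ll Y^{-1}\|W\|.$$
By Chebyshev's inequality, at least half of $\|W'\|^2=\|W\|^2$ comes from the region $|a_2-1|\le1/2$, $\nu\ll1/Z$, $\theta-1\ll1/Y$. Thus both estimates hold when $f$ is $W$ times a suitable fixed nonnegative bump function of the coordinates \eqref{coord}.

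Derivatives in the coordinates \eqref{coord} are right derivatives along bounded combinations of $h$, $X_0/Y$, $E_{21}/Z$, $e_-/A$, $X_{-2}/B$ and their conjugates by $\bar n(\nu)^{-1}$ or $k^{-1}$. By \eqref{adb} these elements have norm $O(\kappa/Y)$. Lemma \ref{std} and Sobolev's inequality in five variables now show that $f$ is a seed.

If $Y=\kappa$, then $|e_-|=A$, so $\|W'-W\|\ll\epsilon\|W\|$. In this case we take
$$f(a\bar n(\nu))=a_1a_2\,W(a\bar n(\nu_1-\nu_2,0,0))\,\eta(A\nu_2/\epsilon)\,\eta(B\nu_3/\epsilon),$$
with $\eta\ge0$ a bump function on $[-1,1]$. Then $\langle W,f\rangle$ is the integral of $\langle W',W\rangle=(1+O(\epsilon))\|W\|^2$ against the two bump functions.
\end{proof}

\section{The Poincar\'e series}\label{Spoin}

Let $\beta$ be a complex measure on $[T/2,3T]$ of total variation at most $T$, and put
\begin{equation}\label{bm}
b_m=m^{-1/2}V(m/N)\int m^{-it}d\beta(t).
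\end{equation}
In Sections \ref{Spoin}--\ref{Sexc} we assume $T^{1+\delta}\le N\le T^{3/2+\delta/2}$, and write $H=N/T$ and $H'=T/H$.

For a seed $f$, let $\Phi(g)=\sum_m\bar b_mm^{-1}f(a(m,1)g)$. By \eqref{four} and a change of variables,
$$\int_{\sN(\bz)\backslash G}\phi\,\bar\Phi=\langle W,f\rangle\sum_mb_m\lambda(m),\qquad\int_{\sN(\bz)\backslash G}|\Phi|^2=\|b\|^2\|f\|^2.$$
At $g=n(x,y,z)a\bar n(\nu)$ with $|x|\le1/2$, the sum over $m$ has the oscillating factor $m^{it}e(mx)$, and each derivative of its amplitude costs $\kappa/N$. By Poisson summation it is negligible unless $-Hx\in[10^{-2},10^2]$. Choose $\upsilon\in C_c^\infty(0,\infty)$ with $0\le\upsilon\le1$ and $\upsilon=1$ on this interval. Put $\Phi_0(g)=\upsilon(-1/(Hx))\Phi(g)$, a function on $\sU(\bz)\backslash G$.

Let $s=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in\Gamma$ and define
$$\Theta(g)=\sum_{j\in\bz}\Phi_0(s\,n(j,0,0)g).$$
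In $\GL(2)$ we have
$$s\begin{pmatrix}1&\xi\\&1\end{pmatrix}=\begin{pmatrix}1&-1/\xi\\&1\end{pmatrix}\begin{pmatrix}1/\xi\\1&\xi\end{pmatrix}.$$
So, with $\xi=x+j$,
\begin{equation}\label{theta}
\begin{split}
\Theta(n(x,y,z)a\bar n(\nu))=\sum_{j,m}&\frac{\bar b_m}m\,\upsilon\Big(\frac\xi H\Big)e\Big(z+jy-\frac m\xi\Big)\\
&\times f\Big(a\Big(\frac{ma_1}\xi,\xi a_2\Big)\bar n\Big(\nu_1+\frac{a_1}{\xi a_2},\nu_2,\nu_3\Big)\Big).
\end{split}
\end{equation}
This function is left $\sN(\bz)$-invariant, and $|\Theta|$ does not depend on $z$. It is supported in the set $\Omega$ of all $na\bar n(\nu)$ with
\begin{equation}\label{omega}
a_1\asymp\frac1T,\qquad a_2\asymp\frac1H,\qquad\nu_1-\nu_2\ll\frac1Z+\frac1T,\qquad\nu_1,\nu_2\ll\frac1A,\qquad\nu_3\ll\frac1B.
\end{equation}
Write $\cP[\Theta](g)=\sum_{\gamma\in\sN(\bz)\backslash\Gamma}\Theta(\gamma g)$. Unfolding, and using Parseval's identity in $y$, we obtain
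\begin{equation}\label{pair}
\langle\phi,\cP[\Theta]\rangle=\langle W,f\rangle\sum_mb_m\lambda(m)+O(T^{-100}),\qquad\int_{\sN(\bz)\backslash G}|\Theta|^2\le\|b\|^2\|f\|^2.
\end{equation}
The part of $\Phi$ removed by $\upsilon$ is harmless here, because its support covers $\Gamma\backslash G$ at most $T^{O(1)}$ times.

\section{Analysis of the character sum}\label{Skl}

For a pair $c=(c_1,c_2)$ of nonzero integers, let $\Gamma_c$ be the set of $\gamma\in\Gamma$ with $\gamma_{31}=c_1$ and $(\gamma^{-1})_{31}=c_2$. Each such $\gamma$ is uniquely of the form
$$\gamma=n'_\gamma w_cn_\gamma^{-1},\qquad w_c=\begin{pmatrix}&&1/c_2\\&-c_2/c_1\\c_1\end{pmatrix},$$
with $n_\gamma=n(x_0,y_0,z_0)$ and $n_\gamma'=n(x_0',y_0',z_0')$. The last row of $\gamma$ is $c_1(1,-x_0,*)$ and its first column is $c_1(z_0',y_0',1)$. For $\gamma^{-1}$ they are $c_2(1,-x_0',*)$ and $c_2(z_0,y_0,1)$. We say that the point $(x_0,y_0)$ \emph{occurs for} $c$. This depends only on its class modulo $\bz^2$.

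Let $d=\gcd(c_1,c_2)$, let $d_\sharp$ be the powerful part of $d$, and put $s(c)=d^{1/2}d_\sharp^{1/4}$.

\begin{lemma}\label{weil}
Let $\vartheta,\vartheta'$ be functions on $\sN(\bz)\backslash\sN(\bq)$ which transform by $e(z)$ under $n(0,0,z)$. Then
$$\sum_{\gamma\in\sN(\bz)\backslash\Gamma_c/\sN(\bz)}\vartheta'(n_\gamma')\overline{\vartheta(n_\gamma)}\ll|c_1c_2|^\varepsilon s(c)\,\|\vartheta\|\,\|\vartheta'\|.$$
The norms are $\ell^2$-norms over the points of $(\bq/\bz)^2$ occurring for $(c_1,c_2)$ and for $(c_2,c_1)$, respectively.
\end{lemma}

\begin{proof}
We may assume that $\vartheta$ and $\vartheta'$ vanish at all other points. Fix $\ell=\gcd(\gamma_{31},\gamma_{32})$, which is the same for $\gamma^{-1}$. Then $c_1=\ell q$, $c_2=\ell q'$, and $x_0=k/q$, $x_0'=k'/q'$ in lowest terms. For $k/q\in[0,1)$ and $y\in c_2^{-1}\bz$, expand
$$\vartheta(n(k/q,y,z))=|c_2|^{-1/2}\sum_{j\bmod c_2}\hat\vartheta(k+jq)e(z+jy),$$
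and treat $\vartheta'$ in the same way. Multiplying $n_\gamma$ on the left by $n(j,0,0)$ replaces $k$ by $k+jq$ and $z_0$ by $z_0+jy_0$. So the terms with the given $\ell$ contribute
$$|c_1c_2|^{-1/2}\sum_{k,k'\bmod\ell qq'}\hat\vartheta'(k')\overline{\hat\vartheta(k)}K(k,k'),\qquad K(k,k')=\sum_\gamma e(z_0'-z_0).$$
The last sum is over those $\gamma\in\sU(\bz)\backslash\Gamma_c/\sU(\bz)$ with $x_0=k/q$ and $x_0'=k'/q'$, where $(k,q)=(k',q')=1$.

Choose $\sigma=\left(\begin{smallmatrix}\alpha&*\\q&-k\end{smallmatrix}\right)$ and $\sigma'=\left(\begin{smallmatrix}\alpha'&*\\q'&-k'\end{smallmatrix}\right)$ in $\SL(2,\bz)$. The matrix $\sigma'\gamma\sigma^{-1}$ and its inverse have last rows $(0,\ell,r)$ and $(0,\ell,r')$. This forces
$$\sigma'\gamma\sigma^{-1}=\begin{pmatrix}-1&t&*\\0&-r'&*\\0&\ell&r\end{pmatrix},\qquad rr'\equiv1\pmod\ell,$$
and the double cosets are indexed by $t\bmod\ell$ and $r\in(\bz/\ell\bz)^\times$. Multiplying out,
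$$z_0'-z_0\equiv\frac{r+\alpha(k'+kr)}{c_1}-\frac{r'+\alpha'(k+k'r')}{c_2}-\frac{t(k'+kr)}\ell\pmod1.$$
The sum over $t$ imposes $\ell\mid k'+kr$, and hence $\ell\mid k+k'r'$. We may then lift $r$ and $r'$ uniquely so that these divisibilities hold modulo $c_1$ and $c_2$. Thus $K=\ell K_0$, where
$$K_0(k,k')=\mathbf 1_{(k,q)=(k',q')=1}\sum_{\substack{r\bmod c_1,\ r'\bmod c_2,\ rr'\equiv1\,(\ell)\\c_1\mid k'+kr,\ \ c_2\mid k+k'r'}}e\Big(\frac r{c_1}-\frac{r'}{c_2}\Big).$$
This kernel has period $c_*=|c_1c_2|/d$, and $|\ell qq'|=c_*d/\ell$. So our bilinear form has norm at most $(d/c_*)^{1/2}\|K_0\|$, where $K_0$ acts on $\ell^2(\bz/c_*\bz)$. It remains to prove $\|K_0\|\ll c_*^{1/2+\varepsilon}d_\sharp^{1/4}$.

By the Chinese remainder theorem, $K_0$ is a tensor product over primes. Let $p^i\,\|\,c_1$ and $p^j\,\|\,c_2$, with $i\ge j$ by symmetry. If $j=0$, the local factor is a submatrix of a Fourier matrix and has norm at most $p^{i/2}$. If $j\ge1$, it is a compression of
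$$\sum_{r\in(\bz/p^i\bz)^\times}e\Big(\frac{vr+v'p^{i-j}\bar r}{p^i}\Big)\,(\text{dilation by }-r),\qquad p\nmid vv'.$$
The eigenvalues of this operator are the Kloosterman sums $S_\psi(v,v'p^{i-j};p^i)$ twisted by Dirichlet characters $\psi$, up to sign. For $i=1$ they are at most $2p^{1/2}$ by Weil \cite{We}. For $i\ge2$ we use
$$|S_\psi(v,v'p^{i-j};p^i)|^2\le\sum_{r\in(\bz/p^i\bz)^\times}\big|S(v(r-1),v'p^{i-j}(\bar r-1);p^i)\big|.$$
The right side is $O(i^2p^{3i/2})$ by \cite[Corollary 11.12]{IK}. If $i>j$, only $r\equiv1\pmod{p^{i-1}}$ contributes, and it is at most $2p^i$. Multiplying the local bounds and summing over $\ell\mid d$ completes the proof.
\end{proof}

\begin{lemma}\label{sumc}
Let $x_0,y_0\in\bq$ have denominators $q_1,q_2$. The sum of $s(c)$ over all $c$ with $|c_1|,|c_2|\le C$ for which $(x_0,y_0)$ occurs is $O(C^{3/2+\varepsilon}(q_1q_2)^{-3/4})$.
\end{lemma}

\begin{proof}
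The last row $(c_1,v_2,v_3)$ of $\gamma$ and the first column $(w_1,w_2,c_2)$ of $\gamma^{-1}$ are primitive, and $c_1w_1+v_2w_2+v_3c_2=0$. Put $g_1=\gcd(c_1,v_2)=|c_1|/q_1$ and $g_2=\gcd(c_2,w_2)=|c_2|/q_2$. Then
$$g_1\mid c_2,\qquad g_2\mid c_1,\qquad d\mid v_2w_2.$$
By the first two relations, $|c_i|=lc_i'$ with $(l,q_1q_2)=1$ and $c_i'\mid(q_1q_2)^\infty$. Moreover $d\mid g_1g_2$. This is clear at primes not dividing both $q_1$ and $q_2$, and at the other primes it follows from the third relation. Hence $\gcd(c_1',c_2')\le c_1'c_2'/(q_1q_2)$, and
$$s(c)\le l^{1/2}l_\sharp^{1/4}\Big(\frac{c_1'c_2'}{q_1q_2}\Big)^{3/4}.$$
Now sum over $l\le C(c_1'c_2')^{-1/2}$, using $\sum_{l\le L}l^{1/2}l_\sharp^{1/4}\ll L^{3/2}$. There are $O(C^\varepsilon)$ pairs $(c_1',c_2')$.
\end{proof}

\section{The norm of the Poincar\'e series}\label{Snorm}

Consider the tuples of powers of two $(C,U,Q_1,Q_2)$ with
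\begin{equation}\label{tuple}
1\le Q_1,Q_2\ll C\ll T/B,\qquad\kappa\ll U\ll T/(AC).
\end{equation}
For each of them put $D=U/Y$ and $D^*=D+U^3C/T$. Let $\mathcal N(x,y,a)$ be the number of $(x_0,y_0)\in\bq^2$ with denominators $q_i\sim Q_i$ such that
\begin{equation}\label{seg}
u=\frac{a_2}{a_1}(x-x_0)\ll U,\qquad u'=\frac{y-y_0}{a_2}\ll U,\qquad u+u'\ll T^\delta D^*.
\end{equation}
The implied constants here are fixed and sufficiently large. Define on $\Omega$ the weight
\begin{equation}\label{weight}
\fm(x,y,a)=1+\sum_{C,U,Q_1,Q_2}\frac{C^{1/2}}{(Q_1Q_2)^{3/4}}\cdot\frac D{D^*}\,\mathcal N(x,y,a).
\end{equation}

\begin{prop}\label{schur}
Let $\chi(x,y)$ be a smooth function on $(\br/\bz)^2$ with $\partial_x^i\partial_y^j\chi\ll_{i,j}(H'/Y)^i(H/Y)^j$. Assume that $H\ge\kappa$ or that $\chi=1$. Then
$$\|\cP[\chi\Theta]\|^2\lle\int_{\sN(\bz)\backslash G}|\chi\Theta|^2\,\fm\,dg+T^{-100}.$$
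\end{prop}

The proof occupies the rest of this section. Put $\Theta_1=\chi\Theta$ and unfold:
$$\|\cP[\Theta_1]\|^2=\sum_{\gamma\in\sN(\bz)\backslash\Gamma}\int_{\sN(\bz)\backslash G}\Theta_1(\gamma g)\overline{\Theta_1(g)}\,dg.$$

\subsection{Diagonal}
Suppose that $g=n(x,y,z)a\bar n(\nu)$ and $\gamma g=n'a'\bar n(\nu')$ both lie in $\Omega$. Then
\begin{equation}\label{rel}
n'^{-1}\gamma\,n(x,y,z)=\rho\,a'\bar n(\omega)a^{-1},\qquad\bar n(\omega)=\bar n(\nu')\bar n(\nu)^{-1},
\end{equation}
where $\rho\asymp1$ is a scalar and $\omega$ satisfies the bounds for $\nu$ in \eqref{omega}. Let $(c_1,v_2,v_3)$ be the last row of $\gamma$ and $(w_1,w_2,c_2)$ the first column of $\gamma^{-1}$. From \eqref{rel},
$$c_1=\frac{\rho\omega_3}{a_1},\qquad c_2=\frac{\omega_1\omega_2-\omega_3}{\rho a_1'},\qquad c_1x+v_2=\frac{\rho\omega_2}{a_2},\qquad c_2y-w_2=\frac{a_2\omega_1}{\rho a_1'}.$$
As $\omega_1\omega_2\ll A^{-2}\le T^{-1-2\delta}$, either $c_1=c_2=0$ or $0<|c_1|\asymp|c_2|\ll T/B$.

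Suppose $c_1=c_2=0$. Then $v_2\ll H/A\le T^{-\delta/2}$, so $v_2=\omega_2=0$ and $\gamma\in\sP(\bz)$. If $H\ge\kappa$, then $w_2\ll T/(HZ)+1/H\ll T^{-\delta}$. Hence $\gamma$ is upper triangular with positive diagonal, that is, $\gamma\in\sN(\bz)$.

If instead $\chi=1$, the terms with $\gamma\in\sP(\bz)$ add up to the sum of $\langle\Phi_0(\gamma\,\cdot),\Phi_0\rangle$ over $\gamma\in\sU(\bz)\backslash\sP(\bz)$. Integration over $\sU$ leaves only those $\gamma$ which fix the character $e(y)$, and the support of $\Phi_0$ then leaves only $\gamma=1$. In both cases the contribution is $\int|\Theta_1|^2$.

\subsection{Off-diagonal: the oscillatory integral}
There are no further terms unless $Z\le B\ll T$, which we now assume. The remaining terms are
\begin{equation}\label{off}
\sum_c\ \sum_{\gamma\in\sN(\bz)\backslash\Gamma_c/\sN(\bz)}\int_G\Theta_1(n_\gamma'w_cg)\overline{\Theta_1(n_\gamma g)}\,dg.
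\end{equation}
Write $g=n(x,y,z)a\bar n(\nu)$ and $w_cg=n(x',y',z')a'\bar n(\omega)\bar n(\nu)$, and set
$$u=\frac{a_2x}{a_1},\quad u'=\frac y{a_2},\quad z^*=z-xy,\quad\Delta=u+\frac{u'z}{z^*}=u+u'+\frac{a_1uu'^2}{z^*}.$$
Comparing rows and columns of the matrices and their inverses gives
\begin{equation}\label{expl}
\begin{gathered}
x'=\frac{c_1x}{c_2^2z^*},\quad y'=-\frac{c_2y}{c_1^2z},\quad z'=\frac1{c_1c_2z},\quad a_1'=-\frac{a_1}{c_1c_2zz^*},\quad a_2'=-\frac{a_2c_2z^*}{c_1^2z^2},\\
\rho=c_1z,\qquad\omega_3=\frac{a_1}z,\qquad\omega_2=u\,\omega_3,\qquad\omega_2-\omega_1=\Delta\,\omega_3.
\end{gathered}
\end{equation}
Let $|c_1|\sim C$ and $\max(\kappa,|u|,|u'|)\sim U$. When $g$ and $w_cg$ lie in $\Omega$, we have
\begin{equation}\label{supp}
|z|\asymp\frac1C,\qquad U\ll\frac T{AC},\qquad\frac{z^*}z-1\ll\frac{U^2C}T\ll\frac UA\ll T^{-2\delta}.
\end{equation}

\begin{lemma}\label{osc}
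Let $\eta$ be a fixed bump function equal to $1$ on $[-1,1]$. Inserting the factor $\eta(\Delta/(T^\delta D))$ in \eqref{off} changes it by a negligible amount.
\end{lemma}

\begin{proof}
Fix $x,y,a,\nu$, and hence $U$ and $D$, and integrate over $z$. The second factor in \eqref{off} is a constant times $e(-z)$. Expand the first factor by \eqref{theta} and fix $j$ and $m$. With $\xi_0=x_0'+j$ and $\xi=\xi_0+x'$, the phase is
$$\Psi=z'-z+\xi_0y'-m/\xi$$
up to a constant. Let $\partial=z\,d/dz$ and $\theta'=ma_1'/(\xi^3a_2'^2)$. On the support of the integrand we have $\xi a_2'\asymp1$, $\theta'=1+O(1/Y)$ and $x'/\xi\ll U/T\ll1/A$. By \eqref{expl},
$$\partial\Psi=-z-z'-\xi a_2'\Big(\frac{\xi_0}\xi\cdot\frac{u'z}{z^*}+\theta'u\Big)=-\xi a_2'\Delta+O(D).$$
Also $\theta'$ is a constant multiple of $(z/\xi z^*)^3$. So for $k\ge1$, by \eqref{supp} and $Y^2\le A$,
$$\partial^k\log\theta'\ll U/A,\qquad\partial^k\Delta\ll U^3C/T\ll D^2,\qquad\partial^{k+1}\Psi\ll|\Delta|+D^2.$$

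We turn to the amplitude. All $\partial$-derivatives of the five coordinates \eqref{coord} of the argument of $f$ are $O(U/\kappa)$. For the second coordinate this follows from $YU/A=U/\kappa$. For the third it follows from $Z\partial^k(\omega_3\Delta)\ll1+ZU^3C^2/T^2\ll U/\kappa$ and $Z\ll T$. The derivatives of the other three are $O(1)$. Since $f$ is a seed, each derivative of it costs $O((U/\kappa)(\kappa/Y))=O(D)$. The same is true of $\chi$ and $\upsilon$.

Split the range $|\Delta|\ge T^\delta D$ smoothly into pieces $|\Delta|\asymp\Lambda$. Each derivative of these cutoffs also costs $O(D)$. On each piece $|\partial\Psi|\asymp\Lambda$, the higher derivatives of $\Psi$ are $O(\Lambda+D^2)$, and the $k$th derivative of the amplitude is $O(T^{O(1)}D^k)$. Repeated integration by parts, as in \cite[Lemma 8.1]{BKY}, shows that the piece is negligible. The remaining sums and integrals have total size $T^{O(1)}$.
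\end{proof}

\subsection{Off-diagonal: Cauchy's inequality}
The inserted factor does not depend on $\gamma$. So we may apply Lemma \ref{weil}, for fixed $c$ and $g$, to $\vartheta(n)=\Theta_1(ng)$ and $\vartheta'(n)=\Theta_1(nw_cg)$. Up to a negligible error, \eqref{off} is then
$$\lle\sum_cs(c)\int_{\mathcal R_c}\big(\|\vartheta\|^2+\|\vartheta'\|^2\big)dg.$$
Here $\mathcal R_c$ is the set where $g,w_cg\in\Omega$ and $\Delta\ll T^\delta D$. The last condition is equivalent to
$$\omega_1-\omega_2\ll T^\delta Y^{-1}\big(\kappa|\omega_3|+|\omega_1|+|\omega_2|\big).$$
It is preserved, up to the constant, when $\bar n(\omega)$ is inverted. Since $w_c^{-1}=w_{(c_2,c_1)}$, the substitution $g\mapsto w_c^{-1}g$ reduces the terms with $\vartheta'$ to those with $\vartheta$.

Now $\|\vartheta\|$ does not depend on $z$, and $u+u'\ll T^\delta D^*$ on $\mathcal R_c$. We claim that for fixed $x,y,a,\nu$, the set of $z$ with $g\in\mathcal R_c$ has measure $O(T^\delta D/(CD^*))$. This is clear from \eqref{supp} if $U^3C/T\le T^\delta D$. Otherwise $U/\kappa$ is large, because $\kappa^3C/T\ll\kappa/Y$. Also $u+u'\ll U^3C/T\ll T^{-2\delta}U$. Hence $|u|\asymp|u'|\asymp U$, and $\Delta$ is monotonic in $z$ with $|\partial\Delta|\asymp U^3C/T$. The claim follows.

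Finally, sum over the points which occur and their translates by $\bz^2$, and then over $c$ by Lemma \ref{sumc}. This produces the weight \eqref{weight} and proves Proposition \ref{schur}. \qed

\section{Analysis of the weight}\label{Sexc}

By \eqref{tuple} and \eqref{par} we have $CU\ll T/A\le T^{1/2}\le A$, and therefore
\begin{equation}\label{gen}
\frac{C^3UD}T=\frac{C(CU)^2}{YT}\ll\frac{A^2}{BY}=1.
\end{equation}
The region \eqref{seg} has area $O(T^\delta UD^*/T)$, and there are $O(Q_1^2Q_2^2)$ points modulo $\bz^2$. So \eqref{gen} gives
\begin{equation}\label{mean}
\int_0^1\!\!\int_0^1\fm(x,y,a)\,dx\,dy\lle1.
\end{equation}

For an individual form we need to know where $\fm$ is large. By a \emph{box} we mean a rectangle in the $(x,y)$-plane with sides $O(Y/H')$ and $O(Y/H)$.

\begin{lemma}\label{large}
Let $H\ge\kappa$ and $M\ge1$. There are $\lle1$ symmetric convex bodies, each of volume $\lle1/M$, with the following property. Suppose $g=n(x,y,z)a\bar n(\nu)\in\Omega$ and that $(x,y)$ lies in a box over which $\sup\fm\ge M$. Then $\bz^3g$ or $g^{-1}\bz^3$ has a nonzero vector in one of these bodies.
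\end{lemma}

\begin{proof}
Fractions with denominator $\sim Q$ are $\gg Q^{-2}$ apart. In \eqref{seg} we may choose $x_0$ first and then $y_0$, or the reverse. Taking the better order gives
$$\mathcal N\lle1+\frac{Q_2^2D^*}H+\frac{Q_1^2D^*}{H'}+\frac{Q_1Q_2U}{T^{1/2}}+\frac{Q_1^2Q_2^2UD^*}T.$$
The last two terms contribute $\lle CU/T^{1/2}+C^3UD/T\ll1$ to $\fm$. If $M\lle1$, the lemma follows from Minkowski's theorem. Otherwise there is a tuple \eqref{tuple} with $\mathcal N\ge1$ somewhere over the box, and with $M\lle\max(M_0,M_1,M_2)$, where
$$M_0=\frac{C^{1/2}D}{(Q_1Q_2)^{3/4}D^*},\qquad M_1=\frac{C^{7/4}D}{HQ_1^{3/4}},\qquad M_2=\frac{C^{7/4}D}{H'Q_2^{3/4}}.$$
Let $(x_0,y_0)$ be a point counted by $\mathcal N$. As $Y\ll U$, the bounds $u,u'\ll U$ hold over the whole box. Scaling $g$ to have determinant one, we compute
\begin{align*}
g^{-1}\cdot{}^t(q_1x_0,q_1,0)&=(a_1a_2)^{1/3}q_1a_2^{-1}\cdot{}^t\big(-u,\ 1+\nu_1u,\ u(\nu_3-\nu_1\nu_2)-\nu_2\big),\\
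(0,q_2,-q_2y_0)\cdot g&=(a_1a_2)^{-1/3}q_2a_2\,\big(\nu_1+u'\nu_3,\ 1+u'\nu_2,\ u'\big).
\end{align*}
The entries in brackets are $O(U)$, $O(1)$ and $O(U/B)$, in this or the reverse order. So these two lattice vectors lie in rectangular bodies, depending only on the tuple, with volumes
$$V_1\asymp\frac{Q_1^3H^2U^2}{TB},\qquad V_2\asymp\frac{Q_2^3H'^2U^2}{TB}.$$
Using $D/D^*\le\min(1,T/(YU^2C))$, together with $CU\ll A$ and $C\ll T/B$, we find
$$M_0^2(V_1V_2)^{1/2}\ll\frac{CU^2}B\cdot\frac D{D^*}\le\frac T{A^2}\le1,\qquad M_1^4V_1\ll\frac{C(CU)^6}{Y^4H^2TB}\ll\frac{\kappa^2}{H^2}\le1.$$
In the same way $M_2^4V_2\ll\kappa^2/H'^2\le T^\delta$. In each case $\min(V_1,V_2)\lle1/M$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{avg}}

\begin{prop}\label{bil}
Let $\|\mu_F\|\le T^{1/2}$ and $N\le T^{3/2+\delta/2}$. Let $b$ be as in \eqref{bm}, with $\|b\|\ll1$. Then
$$\Big|\sum_mb_m\lambda(m)\Big|^2\lle T\big(T^{1/4}+\|\mu_F\|\big).$$
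\end{prop}

\begin{proof}
Take $\kappa=\max(T^{1/4+\delta},\|\mu_F\|)$ and $Y=T^{1/2+\delta}/\kappa$, and let $i\tau$ be a purely imaginary coordinate of $\mu_F$. Then \eqref{par} and \eqref{fam} hold, and $AB=\kappa T^{1+2\delta}$. If $N\le T\kappa$, the claim follows from Cauchy's inequality and \eqref{rs}. So we may assume $H\ge\kappa$. Let $f$ be as in Lemma \ref{seed}.

Choose a smooth partition of unity on $(\br/\bz)^2$ adapted to boxes with sides $\asymp Y/H'$ and $\asymp Y/H$. For a power of two $M$, let $\chi_M$ be the sum of the members on whose box $\sup\fm\sim M$. Only $O(\log T)$ values of $M$ arise. By Proposition \ref{schur} and \eqref{pair},
$$\|\cP[\chi_M\Theta]\|^2\lle M\,\frac{\|W\|^2}{AB}.$$
By Lemmas \ref{large} and \ref{mass}, the integral of $|\phi|^2$ over the support of $\cP[\chi_M\Theta]$ is $\lle\|W\|^2/M$. Applying Cauchy's inequality on this support and summing over $M$, we get
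$$\langle\phi,\cP[\Theta]\rangle\lle\|W\|^2(AB)^{-1/2}.$$
By \eqref{pair} and the lower bound for $\langle W,f\rangle$, this gives $\sum b_m\lambda(m)\lle(AB)^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By \eqref{afe} it suffices to bound $I=\int_{T/2}^{3T}|S_N(t)|^2dt$. For $N\le T$, the mean value theorem \cite[Theorem 9.1]{IK} and \eqref{rs} give $I\lle T$. For $N>T$ and $I\neq0$, take $d\beta=I^{-1/2}\overline{S_N(t)}\,dt$. The dual form of the mean value theorem gives $\|b\|\ll1$, and $\sum b_m\lambda(m)=I^{1/2}$. Proposition \ref{bil} now gives \eqref{maineq}, since $\delta$ is arbitrary. \qed

\subsection{Proof of Theorem \ref{avg}}
We may assume $R\ge T^{1/4+\delta}$. The lengths $N\le T^{1+\delta}$ are covered by the mean value theorem and Weyl's law. For the other lengths take $\kappa=Y=R$ and $\tau=0$. Then $AB=R^5$, and \eqref{fam} holds for every $F$ in the sum. Let $f$ be the common bounded seed of Lemma \ref{seed}, and let $\Theta_t$ be the function \eqref{theta} when $\beta$ is the point mass at $t$.

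The vectors $\phi$ attached to distinct forms are orthogonal, and $\|\phi\|^2\lle\|W\|^2$ by \eqref{norm} and \eqref{rs}. Bessel's inequality, \eqref{pair} and Proposition \ref{schur} with $\chi=1$ give
$$\sum_F|S_N(t)|^2\lle1+(AB)^2YZ\int_{\sN(\bz)\backslash G}|\Theta_t|^2\,\fm\,dg.$$
So it remains to show that
\begin{equation}\label{last}
\int_{T/2}^{3T}\int_{\sN(\bz)\backslash G}|\Theta_t|^2\,\fm\,dg\,dt\lle\frac T{ABYZ}.
\end{equation}
If there are no tuples \eqref{tuple}, then $\fm=1$ and this follows from \eqref{pair}.

Otherwise $Z=B=R^3\ll T$. Fix $g$, apply the mean value theorem in $t$ to the sum over $m$ in \eqref{theta}, and open the square of the sum over $j$. The frequencies $1/\xi$ belonging to distinct $j$ are $\gg H^{-2}$ apart, and the amplitude is smooth in $m$ on the scale $N/Y\ge H^2T^{1/10}$. By Poisson summation in $m$, the cross terms are negligible. There are $O(HN/Y)$ pairs $(j,m)$ in the support of $f$. Hence
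$$\int_{T/2}^{3T}|\Theta_t(g)|^2dt\ll\frac1{N^2}\cdot\frac{HN}Y=\frac1{TY}.$$
Since $\vol(\sN(\bz)\backslash\Omega)\ll T^2/(ABZ)$, the bound \eqref{last} follows from \eqref{mean}. \qed

\end{document}
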